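\documentclass[12pt]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}[theorem]{Question}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand*{\QQ}{\mathbb Q}
\newcommand*{\ZZ}{\mathbb Z}
\newcommand*{\RR}{\mathbb R}
\newcommand*{\CC}{\mathbb C}
\newcommand*{\Af}{\mathbb A}
\newcommand*{\PP}{\mathbb P}
\newcommand*{\Gm}{\mathbb G_m}
\newcommand*{\cE}{\mathcal E}
\newcommand*{\fp}{\mathfrak p}
\newcommand*{\rM}{\widetilde M}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\GW}{GW}
\DeclareMathOperator{\DM}{DM}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Spec}{Spec}
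\DeclareMathOperator{\diag}{diag}
\title{The Level Conjecture for commutative rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Let
\[
  A_n=A[X_1,\dots,X_n]/(1+X_1^2+\dots+X_n^2)
\]
be the ring obtained from a commutative ring $A$ by making $-1$ a
generic sum of $n$ squares, and let $s$ denote the level of a ring.
Dai, Lam and Peng deduced from the Borsuk--Ulam theorem that
$s(A_n)=n$ for $A=\RR$. Arason and Pfister proved that
$s(A_n)=\min(s(A),n)$ whenever $A$ is a field. In 1984, Dai and Lam
conjectured that this formula holds for all commutative rings.

In this note, we prove their conjecture. The main step is a nilpotence
theorem for self-maps of the affine quadric $X_1^2+\dots+X_n^2=-1$ over
fields of characteristic $0$. An explicit identity carries it over to
arbitrary rings, including those in which $2$ is not invertible.
\end{abstract}
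\maketitle

\section{Introduction}
\subsection{The level problem of Dai and Lam}
Let $A$ be a nonzero commutative ring. Its \emph{level} (or
\emph{Stufe}) $s(A)$ is the least $m\ge1$ such that $-1$ is a sum of
$m$ squares in $A$, and is $\infty$ if there is no such $m$. For
$n\ge1$ set
\[
  A_n=A[X_1,\dots,X_n]/(1+X_1^2+\dots+X_n^2).
\]
Clearly $s(A_n)\le\min(s(A),n)$. The \emph{Level Conjecture} of Dai and
Lam \cite{DL} predicts a positive answer to the following question.
\begin{question}\label{que}
  Is $s(A_n)=\min(s(A),n)$ for all $A$ and all $n$?
\end{question}
Pfister proved that the level of a field is $\infty$ or a power of $2$,
and Knebusch asked which integers are levels of rings. Dai, Lam and
Peng \cite{DLP} showed that all positive integers are. They did so by
answering Question \ref{que} for $A=\RR$, with the help of the
Borsuk--Ulam theorem.

Algebraic proofs were then found by Knebusch \cite{Kn} and by Arason
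and Pfister \cite{AP}. The latter authors answered Question \ref{que}
for all fields. We refer to \cite{Hof} for a survey of levels of rings.

The field case settles the question whenever $A$ has a residue field of
level at least $\min(s(A),n)$, for instance if $s(A)=\infty$. But the
residue fields do not determine the level. The ring
$\RR[X,Y,Z]/(1+X^2+Y^2+Z^2)$ has level $3$, while all its residue
fields have level at most $2$. To our knowledge, the general case has
remained open.

We prove the conjecture without any restriction on the ring:
\begin{theorem}\label{main}
  Let $A$ be a nonzero commutative ring and $n\ge1$. Then
  \[
    s\bigl(A[X_1,\dots,X_n]/(1+X_1^2+\dots+X_n^2)\bigr)=\min(s(A),n).
  \]
\end{theorem}

\subsection{Polynomial maps between quadrics}
Set $q_n=X_1^2+\dots+X_n^2$, let $Q_n\subset\Af^n$ be the quadric
$q_n=-1$, and let $\iota\colon Q_{n-1}\to Q_n$ be the inclusion
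$x\mapsto(x,0)$. Then $s(A)\le n$ means that $Q_n(A)\ne\emptyset$, and
$s(A_n)\le m$ means that there is a morphism $Q_n\to Q_m$ over $A$.

If $m=s(A_n)<n$, we can restrict such a morphism to $Q_{m+1}$. It maps
every point of $Q_{m+1}(A)$ to a point of $Q_m(A)$, and a point of
$Q_m(A)$ gives $s(A)\le m$. So Theorem \ref{main} follows from this
statement, for $n\ge2$:
\begin{equation}\label{goal}
  \text{If there is a morphism }F\colon Q_n\to Q_{n-1}\text{ over }A,
  \text{ then }Q_n(A)\ne\emptyset.
\end{equation}

We call a morphism $Q_n\to Q_n$ \emph{extendable} if it is the
restriction of a morphism $\Af^n\to Q_n$. As $Q_n(\CC)$ is homotopy
equivalent to the sphere $S^{n-1}$, this is an algebraic analog of
extending a map from a sphere to the ball. We obtain \eqref{goal} from
the following result about fields.
\begin{theorem}\label{nil}
  Let $K$ be a field of characteristic $0$, let $n\ge2$, and let
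  $F\colon Q_n\to Q_{n-1}$ be a morphism over $K$. Then the iterate
  $(\iota\circ F)^k$ is extendable for some $k\ge1$.
\end{theorem}
Note that the iterates of $\iota\circ F$ are defined over every ring
over which $F$ is defined. So an extension at a generic point of
$\Spec A$ has no denominators along $Q_n$. This allows us to glue it to
a point of $Q_n$ which is only given modulo a large power of the
denominator.

\subsection{Earlier work used in the proof}
The field case of \cite{AP} is the starting point for Theorem
\ref{nil}; its proof is recalled in Section \ref{app}. We also use
Morel's theory of the degree in $\Af^1$-homotopy theory \cite{Mo},
Bachmann's theorem on motives of affine quadrics \cite{Ba}, the affine
representability results of Asok, Hoyois and Wendt \cite{AHW}, and a
theorem of Stavrova \cite{St}. These results are stated in Section
\ref{facts}.

The induction over residue fields in Section \ref{nilp} adapts Rost's
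proof of nilpotence for correspondences on projective quadrics (see
\cite{Br}) to the unstable homotopy category. Lemma \ref{susp} is a
known description of $\PP^1$-suspensions, see \cite{ADF,ADO}.

\section{Proof of Theorem \ref{main}}\label{rings}
In this section we assume Theorem \ref{nil} and prove \eqref{goal}. We
begin with rings of positive characteristic.
\begin{lemma}\label{tors}
  Statement \eqref{goal} holds if $N=0$ in $A$ for some integer
  $N\ge1$.
\end{lemma}
\begin{proof}
  If $n\ge4$, write $N-1$ as a sum of four squares in $\ZZ$. Now let
  $n\le3$. The ring $A$ is a product of a ring of odd characteristic
  and a ring in which $2$ is nilpotent. As $-1$ is a sum of two squares
  modulo every odd integer, we may assume that $2$ is nilpotent in $A$.

  Let $n=2$. Evaluate $F$ at the point $(1,y)$ of $Q_2$ over
  $A[y]/(y^2+2)$. This gives $a,b\in A$ with $(a+by)^2=-1$, that is,
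  $a^2-2b^2=-1$ and $2ab=0$. By the first equation $a$ is a unit. So
  $2b=0$ and $a^2=-1$.

  Let $n=3$. Evaluate $F$ at $(1,1,1)\in Q_3(A/4A)$. This gives
  $a,b,c\in A$ with $a^2+b^2=-(1+4c)$. Since $2$ is nilpotent,
  iteration of $t\mapsto c-2t^2$ yields $t\in A$ with $t+2t^2=c$. Then
  the unit $1+4c$ equals $(1+2t)^2+(2t)^2$. Hence
  \[
    -1=\frac{(a^2+b^2)\bigl((1+2t)^2+(2t)^2\bigr)}{(1+4c)^2}
  \]
  is a sum of two squares.
\end{proof}
The next lemma is the gluing step.
\begin{lemma}\label{glue}
  Let $A$ be Noetherian, and let $\fp$ be a minimal prime whose residue
  field $K$ has characteristic $0$. Let $\Theta\colon Q_n\to Q_n$ be a
  morphism over $A$ which is extendable over $K$. Then there is
  $a\in A\setminus\fp$ such that $Q_n(A/a^2A)\ne\emptyset$ implies
  $Q_n(A)\ne\emptyset$.
\end{lemma}
\begin{proof}
  Write $X=(X_1,\dots,X_n)$, $q=q_n$ and $\phi=1+q$. Represent $\Theta$
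  by $P\in A[X]^n$. Then $\phi(P)=\phi D$ for some $D\in A[X]$.

  An extension over $K$ has the form $P+\phi W$ with $W\in K[X]^n$.
  Lift $W$ to $W_0\in A_\fp[X]^n$, and define $\varepsilon$ by
  $q(P+\phi W_0)=-(1+\varepsilon)$. Then $\varepsilon$ is divisible by
  $\phi$. It is also nilpotent, because its coefficients lie in
  $\fp A_\fp$. As $A_\fp$ is a $\QQ$-algebra, the binomial series for
  $(1+\varepsilon)^{-1/2}$ is a polynomial congruent to $1$ modulo
  $\phi$. Thus
  \[
    (1+\varepsilon)^{-1/2}(P+\phi W_0)=P+\phi W_1
  \]
  for some $W_1\in A_\fp[X]^n$, and $\phi(P+\phi W_1)=0$. We expand
  this equation and cancel the non-zero-divisor $\phi$. With $\cdot$
  the dot product, we get
  \[
    D+2\,P\cdot W_1+\phi\,q(W_1)=0.
  \]
  Now write $W_1=W_2/a$ with $W_2\in A[X]^n$ and $a\notin\fp$. After
  multiplying both $a$ and $W_2$ by a suitable element of
  $A\setminus\fp$, we have
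  \begin{equation}\label{ident}
    a^2D+2a\,P\cdot W_2+\phi\,q(W_2)=0\qquad\text{in }A[X].
  \end{equation}

  Suppose that $Q_n(A/a^2A)\ne\emptyset$. So there are $z\in A^n$ and
  $c\in A$ with $\phi(z)=a^2c$. Set $w=P(z)+ac\,W_2(z)\in A^n$. Then
  \[
    \phi(w)=c\,\bigl(a^2D(z)+2a\,P(z)\cdot W_2(z)+a^2c\,q(W_2(z))\bigr),
  \]
  which vanishes by \eqref{ident}. Hence $w\in Q_n(A)$.
\end{proof}
\begin{proof}[Proof of \eqref{goal}]
  The morphism $F$ is defined over a finitely generated subring, so we
  may assume that $A$ is Noetherian. Suppose that $Q_n(A)=\emptyset$.
  Pick an ideal $I$ which is maximal with $Q_n(A/I)=\emptyset$, and
  replace $A$ by $A/I$. Then $Q_n$ has a point over every proper
  quotient of $A$.

  By Lemma \ref{tors} we have $A\otimes\QQ\ne0$. So $A$ has a minimal
  prime $\fp$ whose residue field $K$ has characteristic $0$. By
  Theorem \ref{nil}, some iterate $\Theta=(\iota\circ F)^k$ is
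  extendable over $K$. Let $a$ be as in Lemma \ref{glue}. Then
  $a^2\ne0$, so $Q_n(A/a^2A)\ne\emptyset$. Therefore
  $Q_n(A)\ne\emptyset$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{nil}}\label{fields}
We may assume that $K$ is finitely generated over $\QQ$, and we fix an
embedding $K\subset\CC$. Set $s=s(K)$ and $\Psi=\iota\circ F$. By the
theorem of Arason and Pfister we have $s\le n-1$.

\subsection{The cases where $F$ is constant}\label{const}
We first show that $F$ is constant if $n\le3$ or $n=s+1$. Of course
$\Psi$ is then extendable.

If $n=2$, this holds because $Q_2$ is geometrically integral and $Q_1$
is finite. Let $n\ge3$. As $q_n$ is isotropic, $Q_n$ has an equation
$uv=g(y)$ with $y\in\Af^{n-2}$. The generic fiber of the function $u$
is the affine space $\Af^{n-2}$ over $L=K(u)$.

Every morphism $\Af^{n-2}_L\to Q_{n-1}$ is constant. For $n=3$ this
follows from the fact that $Q_2$ is geometrically isomorphic to $\Gm$.
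For $n=s+1$, the form $q_{n-1}$ is anisotropic over $K$, hence over
$L(y)$. But the terms of highest degree of a nonconstant morphism would
give an isotropic vector.

So the coordinates of $F$ lie in $K(u)$, and by symmetry in $K(v)$.
Since $u$ and $v$ are algebraically independent, they lie in $K$.

From now on we assume that $n\ge4$ and $n\ge s+2$.

\subsection{Results from $\Af^1$-homotopy theory}\label{facts}
We work in the pointed $\Af^1$-homotopy category over $K$ of Morel and
Voevodsky \cite{MV}, and write $[\cE,\cE']$ for its morphism sets. Let
$T=\Af^1/\Gm\simeq\PP^1\simeq S^1\wedge\Gm$, let $T^j$ be its $j$-th
smash power, and set
\[
  U_j=T^{j-1}\wedge\Gm\simeq\Af^j\setminus0.
\]
The complex realizations of $T^j$, $U_j$ and $Q_n$ are spheres, so
endomorphisms of these spaces have a \emph{degree} in $\ZZ$. The map
$\iota$ is null-homotopic on complex points. Hence $\iota\circ F$ and
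$F\circ\iota$ have degree $0$.

We use the following results.
\begin{itemize}
\item[(a)] \emph{Purity} \cite[\S3, Theorem 2.23]{MV}. Let $Z$ be a
  smooth closed subvariety of codimension $c$ of a smooth variety $X$,
  with trivialized normal bundle. Then
  $X/(X\setminus Z)\simeq T^c\wedge Z_+$, compatibly with transversal
  pullbacks.
\item[(b)] For $j\ge2$, the endomorphism rings of $T^j$ and $U_j$ are
  the Grothendieck--Witt ring $\GW(K)$, see \cite[Corollary 6.43]{Mo}
  and \cite[Theorem 5.1.1]{AFH}. Since $K$ has finite level, all
  elements of rank $0$ in $\GW(K)$ are nilpotent
  \cite[Chapter VIII]{Lam}. So the rank is the only ring homomorphism
  $\GW(K)\to\ZZ$. In particular, it agrees with the degree, and with
  the integer by which an endomorphism acts on the reduced motive.
\item[(c)] Let $j\ge3$, and let $\cE'\to\cE\to\cE''$ be a cofiber
  sequence. Suppose that $\cE'$ and $\cE$ are $(j-1)$-fold simplicial
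  suspensions, and that $\cE''$ is a $j$-fold one. Then
  $[U_j,\cE']\to[U_j,\cE]$ is surjective. Indeed, by Morel's
  connectivity and Hurewicz theorems,
  $\pi_{j-1}^{\Af^1}(\cE')\to\pi_{j-1}^{\Af^1}(\cE)$ is an epimorphism
  of sheaves. Moreover, $[U_j,\cE]$ is the value at $K$ of the $j$-fold
  contraction of $\pi_{j-1}^{\Af^1}(\cE)$, and contraction is exact.
  See \cite[Theorems 6.13, 6.37, 6.38 and Lemma 7.33]{Mo}.
\item[(d)] Over a field of characteristic $0$, the reduced motive
  $\rM(Q_n)$ is $\otimes$-invertible in Voevodsky's category $\DM$ of
  integral motives \cite{Ba}. So its endomorphism ring is $\ZZ$.
\item[(e)] Let $G$ be a trivial or an isotropic absolutely almost
  simple $K$-group, and let $R$ be a smooth $K$-algebra. Then every
  Nisnevich locally trivial $G$-torsor over $R[t]$ is extended from $R$
  \cite[Theorem 3.3.7]{AHW}. Let $H\subset G$ be two such groups, and
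  suppose that $G\to G/H$ is Nisnevich locally split. If two morphisms
  $\Spec R\to G/H$ agree in the unpointed $\Af^1$-homotopy category,
  then they are joined by a chain of polynomial homotopies
  $f\in(G/H)(R[t])$ \cite[Theorem 2.4.2]{AHW}.
\item[(f)] Let $G$ be absolutely almost simple of $K$-rank at least
  $2$. Fix two opposite proper parabolic $K$-subgroups, and let $E(R)$
  be the subgroup of $G(R)$ generated by the $R$-points of their
  unipotent radicals. Then $G(R[t])=G(R)E(R[t])$ for every regular
  $K$-algebra $R$ \cite[Theorem 1.3]{St}.
\end{itemize}

Let $Y\subset\Af^e$ be a smooth hypersurface with equation $g=0$. For
$j\ge1$ set
\[
  Y^{(j)}=\{(u,v,y)\in\Af^j\times\Af^j\times\Af^e : u\cdot v=g(y)\}.
\]
\begin{lemma}\label{susp}
  There is a cofiber sequence $U_j\to Y^{(j)}\to T^j\wedge Y_+$. If $Y$
  is pointed by a $K$-point $o$, then $Y^{(j)}\simeq T^j\wedge Y$.
\end{lemma}
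\begin{proof}
  The open set $V=\{u\ne0\}$ of $Y^{(j)}$ is a Zariski locally trivial
  bundle of affine spaces over $\Af^j\setminus0$. Its complement
  $\Af^j\times Y$ is smooth, with normal bundle trivialized by $u$. So
  the first claim follows from (a).

  The subvariety $\Lambda=\{(u,0,o)\}\cong\Af^j$ meets this complement
  transversally, and $\Lambda\setminus0\to V$ is an equivalence. We
  compute the total cofiber of the square formed by
  $\Lambda\setminus0$, $\Lambda$, $V$ and $Y^{(j)}$ in both orders.
  This gives
  \[
    Y^{(j)}\simeq(Y^{(j)}/V)\big/\bigl(\Lambda/(\Lambda\setminus0)\bigr)
    \simeq(T^j\wedge Y_+)/(T^j\wedge o_+)=T^j\wedge Y.\qedhere
  \]
\end{proof}

\subsection{The cases $n=4$ and $n=5$}\label{small}
Here $s\le2$, so $q_4$ is hyperbolic. We identify $\Af^4$ with the
space of $2\times2$ matrices in such a way that $q_4=-\det$. Then
$Q_4=\SL_2\simeq U_2$. We claim that every morphism
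$\Phi\colon Q_4\to Q_4$ of degree $0$ has an extendable iterate.

As $\SL_2(K)$ is generated by elementary matrices, $\Phi$ is homotopic
to a pointed map. By (b), some iterate $\Phi^k$ is null-homotopic. By
(e) with $G=\SL_2$ and $H=1$, it is joined to the constant map $1$ by a
chain of polynomial homotopies. The group law turns this chain into a
single homotopy $f\colon\SL_2\times\Af^1\to\SL_2$ with
$f(x,0)=\Phi^k(x)$ and $f(x,1)=1$. Write $f=1+(1-t)h(x,t)$ with a
polynomial matrix $h$. For a matrix $x$ with $\delta=\det x\ne0$ set
\[
  \widetilde\Phi(x)=f\bigl(x\diag(1,\delta^{-1}),\,1-\delta^N\bigr)
  =1+\delta^N h\bigl(x\diag(1,\delta^{-1}),\,1-\delta^N\bigr).
\]
For large $N$ this is a polynomial in $x$. It has determinant $1$, and
it agrees with $\Phi^k$ where $\delta=1$. This proves the claim.

For $n=4$ we take $\Phi=\Psi$. For $n=5$ we take $\Phi=F\circ\iota$,
and represent $F$ by a polynomial map
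$\widetilde F\colon\Af^5\to\Af^4$. Then
$\iota\circ\widetilde\Phi\circ\widetilde F$ extends $\Psi^{k+1}$.

\subsection{Nilpotence for $n\ge6$}\label{nilp}
Let $n\ge\max(6,s+2)$ and $Q=Q_n$. Write $n=2sb+r$ with $-s\le r<s$.
The form $q_{2s}$ is an isotropic Pfister form, so it is hyperbolic.
Hence $q_n$ is the orthogonal sum of $j=(n-|r|)/2$ hyperbolic planes
and the form $q_r$ if $r\ge0$, or $-q_{|r|}$ if $r<0$. Therefore
$Q\cong Y^{(j)}$, where
\[
  Y=\begin{cases}
    \{y_0^2+\dots+y_d^2=1\}\text{ with }d=|r|-1<s & \text{if }r<0,\\
    \emptyset & \text{if }r=0,\\
    Q_r & \text{if }r>0.
  \end{cases}
\]

We have $j\ge2$. For if $b=1$ and $r<0$, then $j=n-s$. Otherwise
$j\ge s$, so $6\le n\le2j+s\le3j$. If $r>0$, then $r<s\le j$, so
$n<3j$ and $j\ge3$.

The hypersurface $Y^{(1)}$ has a $K$-point. So Lemma \ref{susp} gives
\begin{equation}\label{conn}
  Q\simeq T^{j-1}\wedge Y^{(1)}.
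\end{equation}
In particular, $Q$ is $\Af^1$-connected. Thus the choice of a base
point does not matter, and $\Psi$ is homotopic to a pointed
endomorphism.

\begin{proposition}\label{prop}
  Let $K\subset\CC$ be a finitely generated field of finite level $s$,
  and let $n\ge\max(6,s+2)$. Then every $\psi\in[Q_n,Q_n]$ of degree
  $0$ has a null-homotopic power.
\end{proposition}
\begin{proof}
  We fix $n$ and use induction on $s$. Every finitely generated
  extension $L$ of $K$ embeds into $\CC$ over $K$. So we may assume
  that $\psi_L$ is nilpotent whenever $s(L)<s$. For $s=1$ this
  assumption is empty.

  Call a pointed space $\cE$ \emph{negligible} if for every
  $f\in[\cE,Q]$ there is $k\ge1$ such that $\psi^kf$ is null. Let
  $\cE'\to\cE\to\cE''$ be a cofiber sequence with $\cE'$ and $\cE''$
  negligible. Then $\cE$ is negligible too. For some $\psi^kf$ is null
  on $\cE'$, so it factors through $\cE''$, and a further power of
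  $\psi$ kills it.

  \smallskip\noindent\emph{Claim.} Let $Z$ be a smooth $K$-variety all
  of whose residue fields have level less than $s$. Then
  $\cE\wedge Z_+$ is negligible for every pointed space $\cE$.
  \smallskip

  Let $W$ be a smooth integral locally closed subvariety of $Z$. By
  induction, some $\psi^k$ is null over $K(W)$. Homotopy classes over
  $K(W)$ are the colimit of those over the dense open subsets of $W$
  \cite[Appendix A]{Hoy}. So after shrinking $W$, the composite of the
  projection $Q\wedge W_+\to Q$ with $\psi^k$ is null. Every map
  $\cE\wedge W_+\to Q$ factors through this projection, by means of the
  diagonal of $W$. Hence $\cE\wedge W_+$ is negligible for all $\cE$.

  By generic smoothness and Noetherian induction, there are open
  subsets $\emptyset=Z_0\subset\dots\subset Z_l=Z$ such that each
  $W_i=Z_i\setminus Z_{i-1}$ is such a subvariety, with trivial normal
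  bundle in $Z_i$. By (a) we have cofiber sequences
  \[
    \cE\wedge(Z_{i-1})_+\to\cE\wedge(Z_i)_+\to
    \cE\wedge T^{c_i}\wedge(W_i)_+,
  \]
  and the claim follows. We now distinguish three cases.

  \smallskip\noindent\emph{Case $r=0$.} Here $Q\simeq U_j$, so $\psi$
  is nilpotent by (b).

  \smallskip\noindent\emph{Case $r<0$.} We point the sphere $Y$ by
  $(-1,0,\dots,0)$, and set $Y'=Y\setminus\{(1,0,\dots,0)\}$. By Lemma
  \ref{susp} and (a), there is a cofiber sequence
  \begin{equation}\label{top}
    T^j\wedge Y'\longrightarrow Q\overset{\pi}{\longrightarrow}T^{j+d}.
  \end{equation}
  We show that its first term is negligible. This is clear for $d=0$,
  where $Y'$ is a point. Let $d\ge1$. The equation $y_0=1$ cuts out of
  $Y'$ the smooth, possibly empty, divisor
  \[
    C=\{y\in\Af^d\setminus0 : q_d(y)=0\}.
  \]
  The stereographic projection $(y_1,\dots,y_d)/(1-y_0)$ identifies
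  $Y'\setminus C$ with $\Af^d\setminus Q_d$. By (a) we get a cofiber
  sequence and an equivalence
  \begin{gather*}
    T^j\wedge(\Af^d\setminus Q_d)\to T^j\wedge Y'\to T^{j+1}\wedge C_+,\\
    S^1\wedge(\Af^d\setminus Q_d)\simeq T\wedge(Q_d)_+.
  \end{gather*}
  Thus the first term of this sequence is
  $T^j\wedge\Gm\wedge(Q_d)_+$. All residue fields of $C$ and of $Q_d$
  have level at most $d<s$. By the claim, $T^j\wedge Y'$ is negligible.

  So \eqref{top} gives $\psi^k=\beta\pi$ for some $k\ge1$ and
  $\beta\in[T^{j+d},Q]$. Consider $\gamma=\pi\beta\in\GW(K)$. As
  $\gamma^2=\pi\psi^k\beta$, and as $\psi$ is null-homotopic on complex
  points, $\gamma$ has rank $0$. By (b) we have $\gamma^l=0$ for some
  $l$. Then $\psi^{k(l+1)}=\beta\gamma^l\pi$ is null.

  \smallskip\noindent\emph{Case $r>0$.} Here $s\ge2$ and $j\ge3$. Lemma
  \ref{susp} gives a cofiber sequence
  \begin{equation}\label{bottom}
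    U_j\overset{\kappa}{\longrightarrow}Q\longrightarrow T^j\wedge Y_+.
  \end{equation}
  Its last term is negligible, because the residue fields of $Y=Q_r$
  have level at most $r<s$. So it suffices to show that a power of
  $\psi$ kills $\kappa$. By \eqref{conn} and (c), there is
  $\gamma\in\GW(K)$ with
  \[
    \psi\kappa=\kappa\gamma.
  \]

  We show that $\gamma$ has even rank. By (d), $\psi$ acts on $\rM(Q)$
  by an integer. This integer is $0$, since $\psi$ is nilpotent over
  the field $K(\sqrt{-1})$ of level $1$. Hence
  $\rk(\gamma)\,\rM(\kappa)=0$. Now \eqref{bottom} gives an exact
  triangle
  \[
    M(Y)(j)[2j-1]\longrightarrow\ZZ(j)[2j-1]
    \xrightarrow{\ \rM(\kappa)\ }\rM(Q).
  \]
  By Voevodsky's cancellation theorem, multiplication by $\rk(\gamma)$
  therefore factors as $\ZZ\to M(Y)\to\ZZ$ in $\DM$. The first map is
  given by a zero-cycle on $Y$. The second one is a multiple of the
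  structure map, since $Y$ is connected. (See \cite{MVW} for these
  facts.) The form $q_{r+1}$ is anisotropic over $K$. By Springer's
  theorem, all closed points of $Y$ thus have even degree. So
  $\rk(\gamma)$ is even.

  Next consider the composite
  \[
    T\simeq\PP^1\to\PP^1/(\PP^1\setminus Q_1)\simeq T\wedge(Q_1)_+\to T.
  \]
  It has degree $2$, because $Q_1$ has two complex points. Its smash
  product with $U_{j-1}$ is an element $\tau\in[U_j,U_j]=\GW(K)$ of
  rank $2$ which factors through $U_j\wedge(Q_1)_+$. This space is
  negligible, as $Q_1=\Spec K(\sqrt{-1})$. So $\psi^k\kappa\tau$ is
  null for some $k$.

  Since $\gamma$ has even rank, it differs from an integer multiple of
  $\tau$ by an element of rank $0$, which is nilpotent. Hence
  $\gamma^l=\tau\gamma'$ for some $l\ge1$ and $\gamma'\in\GW(K)$. Then
  $\psi^{k+l}\kappa=\psi^k\kappa\tau\gamma'$ is null, as required.
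\end{proof}

\subsection{From a null-homotopy to an extension}\label{ext}
We keep the assumption $n\ge\max(6,s+2)$. By Proposition \ref{prop},
some iterate $\Theta=\Psi^k$ is null-homotopic. It remains to show that
$\Theta$ is extendable.

Pick $p\in Q(K)$ in one of the $j\ge2$ hyperbolic planes of $q_n$. Set
$G=\SO(q_n)$, and let $H=\SO(p^\perp)$ be the stabilizer of $p$. Both
groups are absolutely almost simple, since $n\ge6$. The group $H$ is
isotropic, and $G$ has $K$-rank at least $2$. By Witt's theorem for
local rings, $G\to G/H=Q$ is Zariski locally split.

Let $R$ be the coordinate ring of $Q$, and regard $\Theta$ as an
element of $Q(R)$. By (e), there is a chain of polynomial homotopies
from $p$ to $\Theta$. We claim that $\Theta\in E(R)p$. For this, let
$f\in Q(R[t])$ satisfy $f(0)\in E(R)p$. We have to show that
$f(1)\in E(R)p$.

After multiplying $f$ by an element of $E(R)$, we may assume that
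$f(0)=p$. The pullback of the $H$-torsor $G\to Q$ along $f$ is then
trivial for $t=0$. By (e) it is trivial, so $f=gp$ for some
$g\in G(R[t])$. As $g(0)\in H(R)$, we may replace $g$ by $g\,g(0)^{-1}$
and assume that $g(0)=1$. By (f) we have $g=g_0e$ with $g_0\in G(R)$
and $e\in E(R[t])$. Thus $g=e(0)^{-1}e$, and $f(1)=g(1)p\in E(R)p$.

So $\Theta=e_1\cdots e_l\,p$, where each $e_i$ is a morphism from $Q$
to a unipotent radical. As a variety, such a radical is an affine
space. Hence each $e_i$ extends to a morphism $\tilde e_i$ on $\Af^n$,
and $\tilde e_1\cdots\tilde e_l\,p\colon\Af^n\to Q$ extends $\Theta$.

Together with Sections \ref{const} and \ref{small}, this proves Theorem
\ref{nil}, and with it Theorem \ref{main}.

\section{Appendix}\label{app}
For the reader's convenience, we recall why a morphism
$F\colon Q_n\to Q_{n-1}$ over a field $K$ of characteristic $0$ forces
$s(K)\le n-1$. The result is due to Arason and Pfister \cite{AP}.

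Represent $F$ by a polynomial map $F^++F^-$, where $F^+$ is even and
$F^-$ is odd. Multiplying homogeneous parts by powers of $-q_n$ does
not change $F$ on $Q_n$. So we may assume that $F^+$ is homogeneous of
degree $2e$ and $F^-$ is homogeneous of degree $2e+1$.

The common zero locus in $\PP^{n-1}$ of the $n-1$ components of $F^-$
supports a zero-cycle of odd degree $(2e+1)^{n-1}$, namely the
localized top Chern class \cite[\S14.1]{Fu}. So there are an extension
$L/K$ of odd degree and $0\ne x\in L^n$ with $F^-(x)=0$.

Set $c=-q_n(x)$. If $c=0$, then $q_n$ is isotropic over $L$. Otherwise
$x/\sqrt c$ lies on $Q_n$, and
\[
  F(x/\sqrt c)=F^+(x)/c^e\in Q_{n-1}(L),
\]
so $q_n$ is again isotropic over $L$. By Springer's theorem, $q_n$ is
isotropic over $K$. This means that $s(K)\le n-1$.

\end{document}
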